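\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\newcommand{\E}{\mathbf E}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Davis--Kahan for arbitrary matrices]{A Davis--Kahan theorem for arbitrary matrices under random noise, with no gap condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be any square matrix of polynomially bounded norm, and let $E$ have i.i.d.\ sub-Gaussian entries. We show that the quadratic forms of every eigenvector of $A+E$ concentrate like those of a Gaussian vector with an explicit covariance. The error is optimal up to a logarithmic factor. No assumption is made on the gaps, the rank or the normality of $A$. This turns the Davis--Kahan inequality into an asymptotic formula for such noise. We also determine the distribution of the eigenvalues at every scale, with logarithmic error. As an application, we prove that most eigenvectors of a banded Toeplitz matrix with regular symbol delocalize under noise $n^{-\alpha}E$ with $1/2<\alpha<1$.
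\end{abstract}
\maketitle

\section{The Davis--Kahan theorem and its gap condition}

Let $A$ be an $n\times n$ matrix, $E$ a noise matrix, and $\tilde A=A+E$. We write $\|\cdot\|$ and $\|\cdot\|_F$ for the spectral and Frobenius norms, and put $R(z)=(A-z)^{-1}$. An \emph{eigenpair} $(z,v)$ of $\tilde A$ consists of an eigenvalue $z$ and a unit right eigenvector $v$.

Suppose for the moment that $A=\sum_j\lambda_ju_ju_j^*$ is normal. For $S\subset\{1,\dots,n\}$, let $\theta_S(v)$ be the angle between $v$ and the span of $u_j$, $j\in S$. For a single vector, the Davis--Kahan theorem follows from $(A-z)v=-Ev$.

\begin{theorem}[Davis--Kahan \cite{DK}]\label{thm:DK}
If $(z,v)$ is an eigenpair of $\tilde A$ and $\delta=\min_{j\notin S}|\lambda_j-z|>0$, then
\[
\sin\theta_S(v)\le \|E\|/\delta .
\]
\end{theorem}

\begin{remark}[The gap condition]\label{rem:gap}
The bound is useful only when $\delta>\|E\|$. For non-normal $A$, the classical substitute is a contour on which $\|E\|\,\|R(z)\|<1$. Random noise with entries of unit variance has norm of order $\sqrt n$, so both conditions require gaps of at least that size.
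\end{remark}

Tran and Vu \cite{TV} showed that Theorem \ref{thm:DK} is wasteful when the noise is uncorrelated with $A$. They considered symmetric matrices whose gap $\delta_p=\lambda_p-\lambda_{p+1}$ satisfies $4\|E\|\le\delta_p\le|\lambda_p|/4$. For $A$ of rank $r$ and Wigner noise, their bound for the leading $p$-dimensional eigenspace is, up to logarithms,
\begin{equation}\label{eq:TV}
\frac{\sqrt n}{|\lambda_p|}+\frac{r^2}{\delta_p}.
\end{equation}
They expect both terms to be necessary when $r$ is bounded.

Behind such bounds lies a more basic question: given an arbitrary matrix, where does random noise send its eigenvectors and eigenvalues? We answer it for noise with i.i.d.\ entries. The same formula covers isolated eigenvalues, clusters that the noise has merged, and highly non-normal matrices.

The proof reveals the rows of the noise one at a time and follows a conditional expectation of a determinant. At every stage there is a row whose exposure changes this quantity very little, and we reveal that row next.

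Section \ref{sec:results} states the results and compares them with earlier work. Section \ref{sec:key} develops the exposure argument and proves a key lemma, from which Section \ref{sec:proofs} derives the theorems. Section \ref{sec:app} treats Toeplitz matrices. Two technical lemmas are proved in Section \ref{sec:lemmas}.

\section{New results}\label{sec:results}

From now on, the $n^2$ entries of $E$ are independent copies of a fixed sub-Gaussian variable with mean $0$ and $\E|E_{ij}|^2=1$. Its real and imaginary parts are independent; real and discrete variables are allowed. Fix $\gamma\ge1$ and $D>0$, and let $n\geq2$. The only assumption on $A\in\C^{n\times n}$ is
\[
\|A\|\le n^\gamma .
\]
The positive constants $C,c$ depend only on $\gamma$, $D$ and the law of the entries. To treat $A+\sigma E$, apply the results to $A/\sigma$. Polynomially small noise is therefore included.

For $z\in\C$, put $M_z=(A-z)^*(A-z)$. Let $t(z)$ be the smallest $t\ge0$ with $\tr(M_z+t)^{-1}\le1$, where the trace is infinite if $M_z+t$ is singular. Define
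\[
\Sigma_z=(M_z+t(z))^{-1}.
\]
Thus $t(z)\le n$, and $t(z)=0$ exactly when $\|R(z)\|_F\le1$. Otherwise $\tr\Sigma_z=1$. For Hermitian $H$ and positive definite $G$, write
\[
\|H\|_G=\|G^{1/2}HG^{1/2}\|_F=(\tr GHGH)^{1/2}.
\]
This quantity is increasing in $G$ for the positive semidefinite order $\preceq$.

\begin{theorem}\label{thm:main}
Let $H$ be a deterministic Hermitian matrix. With probability at least $1-Cn^{-D}$, every eigenpair $(z,v)$ of $A+E$ satisfies
\begin{equation}\label{eq:main}
\big|v^*Hv-\tr(\Sigma_zH)\big|\le C\log^2 n\;\|H\|_{\Sigma_z}.
\end{equation}
\end{theorem}

If $g$ is a centered, circularly symmetric complex Gaussian vector with covariance $\Sigma_z$, then $g^*Hg$ has mean $\tr(\Sigma_zH)$ and standard deviation $\|H\|_{\Sigma_z}$. So \eqref{eq:main} is a Hanson--Wright inequality for eigenvectors.

Take $H=W^*W$ for a deterministic matrix $W$. Since $\|H\|_{\Sigma}\le\|W\Sigma^{1/2}\|\,\|W\Sigma^{1/2}\|_F$, dividing \eqref{eq:main} by $\|Wv\|+\|W\Sigma_z^{1/2}\|_F$ gives
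\begin{equation}\label{eq:W}
\Big|\,\|Wv\|-\|W\Sigma_z^{1/2}\|_F\Big|\le C\log^2n\;\|W\Sigma_z^{1/2}\| .
\end{equation}
A spectral projection $W$ yields the following form of Theorem \ref{thm:DK}.

\begin{corollary}\label{cor:sine}
Let $A$ be normal and fix $S$. With probability at least $1-Cn^{-D}$, every eigenpair $(z,v)$ of $A+E$ satisfies
\[
\sin\theta_S(v)=\Big(\sum_{j\notin S}\frac1{|\lambda_j-z|^2+t(z)}\Big)^{1/2}
+O\Big(\frac{\log^2n}{\sqrt{\delta^2+t(z)}}\Big),
\]
where $\delta=\min_{j\notin S}|\lambda_j-z|$.
\end{corollary}

The choice $W=I$ leads to a replacement for the contour condition in Remark \ref{rem:gap}.

\begin{corollary}\label{cor:gap}
Let $A$ be arbitrary. With probability at least $1-Cn^{-D}$, the set
\[
\mathcal G=\{z:\ \|R(z)\|_F+C\log^2n\,\|R(z)\|<1\}
\]
contains no eigenvalue of $A+sE$ for any $s\in[0,1]$. In particular, every contour in $\mathcal G$ encloses equally many eigenvalues of $A$ and of $A+E$.
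\end{corollary}

To compare with \eqref{eq:TV}, let $A$ be symmetric of rank $r<n$. Let $\lambda_p$ be a simple eigenvalue at distance $\delta$ from the rest of the spectrum. Assume that $|\lambda_p|\ge(1+\varepsilon)\sqrt n$ for a fixed $\varepsilon>0$, and that $\delta/(\sqrt r+\log^2n)$ exceeds a large constant. Corollary \ref{cor:gap} gives exactly one eigenvalue $z$ in a disc of radius $C_\varepsilon(\sqrt r+\log^2n)$ about $\lambda_p$. The indices $j\ne p$ contribute at most $1-c_\varepsilon$ to $\tr\Sigma_z$, so $t(z)=O_\varepsilon(1)$. Corollary \ref{cor:sine} becomes
\[
\sin\angle(v,u_p)=\frac{\sqrt n}{|\lambda_p|}+O_\varepsilon\Big(\frac{\sqrt r+\log^2n}{\delta}\Big).
\]
In this noise model the first term of \eqref{eq:TV} is thus exact, with constant $1$, and a polylogarithmic gap suffices when $r$ is bounded.

\medskip
{\bf\noindent The eigenvalues.} Theorem \ref{thm:main} describes $v$ in terms of $z$. To describe the eigenvalues themselves, set
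\[
\Phi_A(z)=\max_{t\ge0}\big[\log\det(M_z+t)-t\big],\qquad \nu_A=\frac1{4\pi}\Delta\Phi_A .
\]
The maximum is attained at $t(z)$. By the Cauchy--Binet formula, $\det(M_z+t)$ is a sum of squared moduli of polynomials in $z$. Hence the continuous function $\Phi_A$ is subharmonic. It equals $\log|\det(A-z)|^2$ when $\|R(z)\|_F\le1$. Therefore $\nu_A$ is a positive measure of mass $n$, which vanishes on $\{\|R\|_F<1\}$.

\begin{theorem}\label{thm:values}
Let $\tilde\lambda_1,\dots,\tilde\lambda_n$ be the eigenvalues of $A+E$. For every $C^2$ function $\phi$ supported in $\{|z|\le n^\gamma\}$,
\[
\E\Big|\sum_j\phi(\tilde\lambda_j)-\int\phi\,d\nu_A\Big|
\le C\log n\,\|\Delta\phi\|_{L^1}+Cn^{-D}\|\Delta\phi\|_{L^\infty}.
\]
\end{theorem}

The norm $\|\Delta\phi\|_{L^1}$ is invariant under dilation. A smoothed eigenvalue count is therefore determined up to $O(\log n)$ at every polynomial scale.

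\medskip
{\bf\noindent Sharpness.} Let $A=0$ and let $E$ be standard complex Gaussian. Then $\Sigma_z=I/n$ for $|z|\le\sqrt n$, and the eigenvectors are uniformly distributed on the sphere. For traceless $H$, the fluctuation of $v^*Hv$ has order $\|H\|_F/n=\|H\|_{\Sigma_z}$. So only the logarithmic factor in \eqref{eq:main} can be improved in general. In the same example $\|R(z)\|_F=\sqrt n/|z|$, and the circular law shows that the threshold $1$ in Corollary \ref{cor:gap} is optimal.

We do not claim that the power of the logarithm is optimal. We also do not treat symmetric noise or unequal variances, so our results do not contain those of \cite{TV}.

\medskip
{\bf\noindent Related results.} Improvements of the Davis--Kahan bound for symmetric eigenvalue problems and singular subspaces appear in \cite{OVW,TV,TV2,LWW}. For noise with independent entries, the isolated eigenvalues of low-rank matrices are studied in \cite{Tao}, and their eigenvectors in \cite{CCF,CWC}. The last paper allows small gaps.

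The closest predecessor of Theorem \ref{thm:main} known to us is due to Cipolloni, Erd\H os, Henheik and Schr\"oder \cite{CEHS}. They prove concentration of quadratic forms of bulk singular vectors when $\|A\|=O(\sqrt n)$, with error $n^{-1/2+\varepsilon}\|H\|$. Theorem \ref{thm:main} needs no bulk condition, allows the signal to exceed the noise by any power of $n$, and adapts the error to $H$. For $A=0$ and $H$ of rank one, it gives $\|v\|_\infty\le C\log n/\sqrt n$. Such delocalization goes back to Rudelson and Vershynin \cite{RVdel}, and the optimal factor $\sqrt{\log n}$ in that case is due to Cipolloni and Landon \cite{CL}.

The function $t(z)$ and the measure $\nu_A$ are known from the Brown measure of a sum with a free circular element; see \cite{BC,Zh}. Bordenave and Capitaine \cite{BC} identified the threshold $\|R\|_F=1$ asymptotically, for suitably convergent sequences with $\|A\|=O(\sqrt n)$. Global universality is due to Tao and Vu \cite{TaoVu2}. Local laws are proved in \cite{BYY} for $A=0$, and in \cite{CCEJ} for deformations of norm $O(\sqrt n)$ under regularity assumptions. For polynomially small noise, Vogel and Zeitouni \cite{VZ} give a deterministic equivalent for the normalized log-determinant. To our knowledge, Theorems \ref{thm:main} and \ref{thm:values} are the first results of this precision that are uniform over all $A$ of polynomial norm.

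Several ingredients of the proof are borrowed. Computing a determinant by row exposure is Girko's method of perpendiculars; see \cite{NV}. The second moment of the characteristic polynomial is used in \cite{FK,BCG}. Conditional expected characteristic polynomials are central to \cite{MSS}. Our process is also a discrete relative of the random characteristics of \cite{SW}.

\section{The row exposure argument and a key lemma}\label{sec:key}

Append $L$ columns of fresh noise to $\tilde A-z$. If $v$ is an eigenvector for $z$, then $(v,0)$ lies in the kernel of the enlarged matrix. It is therefore enough to understand all vectors in the kernel of a slightly rectangular matrix.

\begin{lemma}[Key lemma]\label{lem:key}
There are constants $C_0,C,c$, depending only on the law of the entries, with the following property. Let $L\ge C_0\log^2n$ be an integer. Let $B$ be a deterministic $n\times(n+L)$ matrix, $X$ a noise matrix of the same size, and $H$ a deterministic Hermitian matrix of size $n+L$. Choose $t_0>0$ so that $G_0=(B^*B+t_0)^{-1}$ has trace $1$. Then, with probability at least $1-e^{-c\sqrt L}$, every unit vector $v\in\ker(B+X)$ satisfies
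\[
|v^*Hv-\tr(G_0H)|\le CL\,\|H\|_{G_0}.
\]
\end{lemma}

\subsection{Exposing one row}
In this subsection $L\ge0$ is arbitrary. Let $b_i$ and $x_i$ be the columns of $B^*$ and $X^*$. A \emph{state} consists of a set $\mathcal I$ of $m$ unexposed indices and a subspace $\K\subset\C^{n+L}$ of dimension $m+L$. Initially $\mathcal I=\{1,\dots,n\}$ and $\K=\C^{n+L}$. Within a state, \emph{all vectors are projected onto $\K$ and all matrices are compressed to $\K$}. Put
\[
M=\sum_{i\in \mathcal I}b_ib_i^*,\qquad
Z(s)=\int_0^\infty e^{-t}\det(M+sH+t)\,dt ,
\]
where the empty determinant is $1$. The polynomial $Z$ is positive at $0$. We follow the two numbers
\[
h=(\log Z)'(0),\qquad q=-(\log Z)''(0).
\]

The kernel of $M$ has dimension at least $L$. A translation of $t$ therefore shows that replacing $H$ by $H-\tau$, for real $\tau$, changes $Z(s)$ into $e^{-s\tau}Z(s)+O(s^{L+1})$. For $L\ge2$ this gives
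\begin{equation}\label{eq:shift}
h(H-\tau)=h(H)-\tau,\qquad q(H-\tau)=q(H).
\end{equation}

To expose $i\in \mathcal I$, reveal $x_i$ and let $y\in\K$ be the projection of $b_i+x_i$. If $y\ne0$, the next state is $(\mathcal I\setminus\{i\},\K\cap y^\perp)$. We mark its quantities by the superscript $+$. After $n$ such steps, $\K=\ker(B+X)$.

For a pair $f=(a,Q)$ consisting of a vector and a Hermitian matrix, write
\[
|f|^2=\|a\|^2+\|Q\|_F^2,\qquad
\xi[f]=2\operatorname{Re}x_i^*a+x_i^*Qx_i-\tr Q .
\]
If $f$ is independent of $x_i$, then Hoeffding's inequality and the Hanson--Wright inequality \cite{RVhw} give, conditionally on $f$,
\begin{equation}\label{eq:HW}
\E\,\xi[f]=0,\qquad \|\xi[f]\|_{\psi_1}\le C|f| .
\end{equation}
Here $\|Y\|_{\psi_1}=\inf\{a>0:\E e^{|Y|/a}\le2\}$. With $\adj$ denoting the adjugate, define
\[
f_i(s)=\frac1{Z(s)}\int_0^\infty e^{-t}\Big(\adj(M+sH+t)\,b_i,\ \adj(M+sH+t-b_ib_i^*)\Big)dt .
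\]

\begin{lemma}\label{lem:step}
As $s\to0$,
\[
\|y\|^2Z^+(s)=Z(s)\big(1+\xi[f_i(s)]\big)+O(s^{L+1}),
\]
where the left side is read as $0$ if $y=0$. Moreover, if $f_i(0)=(a,Q)$, then $1+\xi[f_i(0)]=y^*Qy$.
\end{lemma}

\begin{proof}
Write $b=b_i$ and $Y=M+sH+t-bb^*$. The determinant of the compression of $Y$ to $y^\perp$, multiplied by $\|y\|^2$, equals $y^*\adj(Y)y$. We expand this expression using
\begin{gather*}
\adj(Y)b=\adj(Y+bb^*)b,\qquad \tr\adj Y=\partial_t\det Y,\\
b^*\adj(Y)b=\det(Y+bb^*)-\det Y .
\end{gather*}
The result is
\[
y^*\adj(Y)y=\det(Y+bb^*)+(\partial_t-1)\det Y+\xi\big[(\adj(Y+bb^*)b,\adj Y)\big].
\]
Integrate against $e^{-t}dt$. The middle term contributes $-\det(M-bb^*+sH)$. This is $O(s^{L+1})$, because $M-bb^*$ has rank at most $m-1$. Both claims follow.
\end{proof}

The next two lemmas bound the total influence of all the unexposed rows. The bounds hold in every state, and their constants are absolute. They are proved in Section \ref{sec:lemmas}.

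\begin{lemma}\label{lem:size}
We have $\sum_{i\in \mathcal I}|f_i(0)|^2\le3$. If $L\ge1$, then $|f_i(0)|^2\le2/L$ for each $i$. If $L=0$, then
\[
1+\xi[f_i(0)]\ge \frac{c\,\|y\|^2}{(\|M\|+n)^2}.
\]
\end{lemma}

\begin{lemma}\label{lem:der}
Let $L\ge8$, let $G_0=(M+t_0)^{-1}$ have trace $1$ with $t_0>0$, and put $\kappa=\|H\|_{G_0}$. Then
\begin{gather}
|h-\tr(G_0H)|\le C\kappa,\qquad
c\min_{\tau\in\mathbb R}\|H-\tau\|_{G_0}^2\le q\le C\kappa^2,\label{eq:hq}\\
\sum_{i\in \mathcal I}|f_i'(0)|^2\le \frac{C\kappa^2}L,\qquad
\sum_{i\in \mathcal I}|f_i''(0)|^2\le \frac{C\kappa^4}L.\label{eq:der}
\end{gather}
\end{lemma}

\subsection{Proof of the key lemma}
We may assume $H\neq0$. Scale $H$ so that $\|H\|_{G_0}$ is a small absolute constant. By \eqref{eq:hq}, initially $q\le1$ and $|h-\tr(G_0H)|\le1$.

Suppose that the current state has $m\ge1$ and $q\le2$. By \eqref{eq:shift}, the increments of $h$ and $q$ do not change when a scalar is subtracted from $H$. For this step, subtract the minimizing $\tau$ in \eqref{eq:hq}, so that $\kappa\le C$. By Lemmas \ref{lem:size} and \ref{lem:der}, some $i\in \mathcal I$ satisfies
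\[
|f_i(0)|^2+L|f_i'(0)|^2+L|f_i''(0)|^2\le C/m .
\]
Expose the least such $i$. The choice depends only on rows already revealed, so $x_i$ still has its original law.

Put $\xi_j=\xi[f_i^{(j)}(0)]$ for $j=0,1,2$. Conditionally on the past, these variables are centered, and
\[
\|\xi_0\|_{\psi_1}\le \frac{C}{\sqrt{\max(m,L)}},\qquad
\|\xi_1\|_{\psi_1}+\|\xi_2\|_{\psi_1}\le\frac C{\sqrt{mL}} .
\]
Call the step \emph{good} if $|\xi_0|\le1/2$ and $|\xi_1|\le1$. It fails to be good with conditional probability at most $4e^{-c\sqrt L}$. In a good step, Lemma \ref{lem:step} shows that $y\ne0$ and that
\[
h^+-h=\frac{\xi_1}{1+\xi_0},\qquad
q^+-q=-\frac{\xi_2}{1+\xi_0}+\frac{\xi_1^2}{(1+\xi_0)^2}.
\]
Let $d_1,d_2$ be these two increments if the step is good, and $0$ otherwise. In both cases $|d_1|+|d_2|\le6(|\xi_1|+|\xi_2|)$ and
\[
|d_1-\xi_1|+|d_2+\xi_2|\le C(|\xi_0|+|\xi_1|)(|\xi_1|+|\xi_2|).
\]
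Consequently, conditionally on the past,
\[
\|d_j\|_{\psi_1}\le \frac C{\sqrt{mL}},\qquad |\E d_j|\le\frac C{m\sqrt L}.
\]

Stop the process after a step that is not good, or as soon as $q>2$, and set all later increments to $0$. The absolute values of the conditional means sum to at most $C\log n/\sqrt L$, which is at most $1/2$ if $C_0$ is large. For $\vartheta=\pm c\sqrt L$ with $c$ small, we also have
\[
\E\exp\big(\vartheta(d_j-\E d_j)\big)\le e^{C/m}.
\]
By the maximal inequality for nonnegative supermartingales, all partial sums of the centered increments lie in $[-1/2,1/2]$, except with probability $4\exp(C\log n-c\sqrt L/2)$.

Thus, for large $C_0$, the following holds with probability at least $1-e^{-c\sqrt L}$. Every step is good, and $h$ and $q$ stay within $1$ of their initial values. In particular, the process reaches $m=0$.

In the final state, $\K=\ker(B+X)$ has dimension $L$ and $M=0$. If $\tr H=0$ on $\K$, then
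\[
Z(s)=L!-\tfrac12(L-2)!\,\|H\|_F^2\,s^2+O(s^3).
\]
Together with \eqref{eq:shift}, this shows that in general $\|H-h\|_F^2=L(L-1)q$ on $\K$. Hence $|v^*Hv-h|\le\sqrt2L$ for every unit vector $v\in\K$. The final $h$ is within $2$ of the initial $\tr(G_0H)$, and the lemma follows. \qed

\section{Proofs of the main results}\label{sec:proofs}

We may assume that $n$ is large.

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:main}
Put $\epsilon=n^{-3\gamma}$. We prove \eqref{eq:main} for all $z$ and all unit vectors $v$ with $\|(\tilde A-z)v\|\le\epsilon$. By \eqref{eq:HW}, we have $\|E\|\le\|E\|_F\le2n$ with probability at least $1-2e^{-cn}$. On this event, every such $z$ lies in the disc $|z|\le4n^\gamma$. Fix an $\epsilon$-net of this disc with $O(n^{8\gamma})$ points.

Let $L=\lceil C_1\log^2n\rceil$ with $C_1$ large, and let $E'$ be an independent $n\times L$ noise matrix. For each point $w$ of the net, apply Lemma \ref{lem:key} to $H\oplus0$ and to
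\[
Y_w=[\,A-w,\ 0\,]+[\,E,\ E'\,].
\]

We also need the least singular value of $Y_w$. If $P$ is a projection of rank $L$ independent of $x_i$, then $\|P(b_i+x_i)\|^2$ has mean $\|Pb_i\|^2+L$. By \eqref{eq:HW}, it is at least $1$ with probability at least $1-2e^{-c\sqrt L}$. So, except with probability $2ne^{-c\sqrt L}$, every row of $Y_w$ is at distance at least $1$ from the span of the others. The inverse squares of these distances sum to $\tr(Y_wY_w^*)^{-1}$; see \cite[Lemma A.4]{TaoVu2}. Hence $Y_wY_w^*\succeq1/n$.

For large $C_1$, all these events hold on the whole net with probability at least $1-Cn^{-D}$. Given $(z,v)$, choose a net point $w$ with $|w-z|\le\epsilon$. Then $\|Y_w(v,0)\|\le2\epsilon$, so $(v,0)$ is within $4\sqrt n\,\epsilon$ of a unit vector in $\ker Y_w$. Therefore
\begin{equation}\label{eq:net}
|v^*Hv-\tr(G_1H)|\le CL\|H\|_{G_1}+C\sqrt n\,\epsilon\|H\| ,
\end{equation}
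where $G_1=(M_w+t_0)^{-1}$ and $\tr G_1=1-L/t_0$. Note that $L\le t_0\le n+L$.

It remains to replace $G_1$ by $\Sigma=\Sigma_z$. Put
\[
\eta=\|M_z-M_w\|\le Cn^{-2\gamma},\qquad G_2=(M_z+t_0+\eta)^{-1}.
\]
Then $G_2\preceq G_1\preceq(1+2\eta)G_2$. In particular $\tr G_2<1$, so $d:=t_0+\eta-t(z)\ge0$ and $G_2\preceq\Sigma$. This gives
\[
\|H\|_{G_1}\le2\|H\|_\Sigma,\qquad |\tr (G_1-G_2)H|\le2\eta\|H\| .
\]
Since $\Sigma-G_2=d\,\Sigma^{1/2}G_2\Sigma^{1/2}$, we have $|\tr(\Sigma-G_2)H|\le d\|G_2\|_F\|H\|_\Sigma$. Moreover,
\[
d^2\|G_2\|_F^2\le d\tr(\Sigma-G_2)\le(t_0+\eta)(L/t_0+2\eta)\le CL .
\]
Finally, $\Sigma\succeq cn^{-2\gamma}$, so $\|H\|\le Cn^{2\gamma}\|H\|_\Sigma$. Substituting these bounds into \eqref{eq:net} gives \eqref{eq:main}. \qed

\subsection{Proof of Corollary \ref{cor:gap}}
Assume $\|E\|\le2n$. On $\mathcal G$ we have $\|R(z)\|<1$, which settles $s\le1/(2n)$. Take a grid of mesh $n^{-3\gamma-10}$ in $[1/(2n),1]$. For every grid point $s'$, apply the statement proved in Subsection \ref{sub:main} to $A/s'$ and $H=I$. We use $\gamma+2$ in place of $\gamma$, and enlarge $D$ to allow a union bound.

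Suppose that $(z,v)$ is an eigenpair of $A+sE$ with $z\in\mathcal G$, and let $s'$ be the grid point nearest to $s$. Then
\[
\|(A/s'+E-z/s')v\|\le n^{-3(\gamma+2)} .
\]
The resolvent of $A/s'$ at $z/s'$ is $s'R(z)$, whose Frobenius norm is less than $1$. The corresponding matrix $\Sigma$ is therefore $s'^2R(z)R(z)^*$. Now \eqref{eq:W} with $W=I$ gives $1\le\|R(z)\|_F+C\log^2n\,\|R(z)\|$, a contradiction. The last assertion follows from the continuity of the eigenvalues in $s$. \qed

\subsection{Proof of Theorem \ref{thm:values}}
We use the least singular value bound of Tao and Vu \cite[Theorem 2.1]{TaoVu1}. Let the entries of $E$ be i.i.d.\ copies of a variable with finite nonzero variance. For any $\gamma',D'>0$ there is $b>0$ such that
\[
\mathbf P\big(\|(B+E)^{-1}\|\ge n^b\big)=O(n^{-D'})
\]
uniformly over deterministic $B$ with $\|B\|\le n^{\gamma'}$. Fix $z$ with $|z|\le n^\gamma$. Apply this to $B=A-z$ with $D'$ large, and let $\mathcal E_z$ be the event $\|(\tilde A-z)^{-1}\|<n^b$.

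Run the exposure process with $L=0$ and $X=E$. At each step choose a row with $|f_i(0)|^2\le3/m$, and write $\xi^{(m)}=\xi[f_i(0)]$. If $y=0$ at some step, stop and set the later variables to $0$. Let $Z_0$ be the initial value of $Z(0)$. The product of the numbers $\|y\|^2$ is $|\det(\tilde A-z)|^2$, so Lemma \ref{lem:step} gives
\[
|\det(\tilde A-z)|^2=Z_0\prod_{m=1}^n(1+\xi^{(m)}).
\]
All factors are nonnegative. On $\mathcal E_z$ each $\|y\|$ is at least $n^{-b}$. By Lemma \ref{lem:size}, each factor is then at least $n^{-b'}$, for a constant $b'\ge1$.

Put $\ell(x)=\log\max(1+x,n^{-b'})$ and $W=\sum_m\ell(\xi^{(m)})$. Considering $x\ge-1/2$ and $x<-1/2$ separately, we see that
\[
\ell(x)\ge x-x^2-16b'x^4\log n .
\]
By \eqref{eq:HW},
\[
\E W\ge-C\sum_{m=1}^n\Big(\frac1m+\frac{\log n}{m^2}\Big)\ge-C\log n .
\]
Also $\E e^W\le(1+n^{-b'})^n\le e$. Hence $\E|W|\le C\log n$.

Next we compare $Z_0=\int_0^\infty e^{-t}\det(M_z+t)\,dt$ with $\Phi_A(z)$. Integrating over $t\ge t(z)$ gives $Z_0\ge e^{\Phi_A(z)}$. The integrand is at most $e^{\Phi_A(z)}$, and its logarithmic derivative is at most $-1/2$ for $t\ge2n$. So $Z_0\le(2n+2)e^{\Phi_A(z)}$. For $U(z)=\log|\det(\tilde A-z)|^2-\Phi_A(z)$ we obtain
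\begin{equation}\label{eq:U}
\E\big[|U(z)|\mathbf 1_{\mathcal E_z}\big]\le C\log n .
\end{equation}

By Green's formula, the difference in the theorem equals $\frac1{4\pi}\int U\Delta\phi$. The contribution of $U\mathbf 1_{\mathcal E_z}$ is bounded by \eqref{eq:U}. For the rest, note that $-1\le\Phi_A\le Cn\log n$ on the disc and that $\log|z|$ is locally square integrable. Hence
\[
\E\int_{|z|\le n^\gamma}U^2\le Cn^{2\gamma+3}.
\]
By the Cauchy--Schwarz inequality, $U\mathbf 1_{\mathcal E_z^c}$ contributes at most $Cn^{2\gamma+2-D'/2}\|\Delta\phi\|_{L^\infty}$. Taking $D'$ large finishes the proof. \qed

\section{An application: Eigenvectors of noisy Toeplitz matrices}\label{sec:app}

Fix a Laurent polynomial $p(w)=\sum_jc_jw^j$ whose derivative does not vanish on the unit circle. Let $T_n=(c_{j-i})_{i,j\le n}$ be its Toeplitz matrix. The Jordan block corresponds to $p(w)=w$.

For $\alpha>1$, Basak, Vogel and Zeitouni \cite{BVZ} proved, under assumptions on the symbol and the noise, that most eigenvectors of $T_n+n^{-\alpha}E$ localize on about $n/\log n$ coordinates. To our knowledge, the range $1/2<\alpha<1$ has remained open. The noise there still tends to zero in norm, but the behavior is the opposite one.

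\begin{theorem}\label{thm:toep}
Let $1/2<\alpha<1$. With probability $1-o(1)$, for all but $o(n)$ eigenvalues of $T_n+n^{-\alpha}E$, every corresponding unit eigenvector $v$ satisfies
\[
\sum_{i\in J}|v_i|^2=\frac{|J|}n+O\big(n^{-(1-\alpha)/2}\log^2n\big)
\]
for all intervals $J\subset\{1,\dots,n\}$.
\end{theorem}

\begin{proof}
Constants may now depend on $p$ and $\alpha$. Put $k=n^{1-\alpha}$ and $A=n^\alpha T_n$. Let $N$ be the circulant matrix with the same band as $A$. It is normal, with eigenvalues $\lambda_j=n^\alpha p(e^{2\pi ij/n})$, and $A-N$ has bounded rank. Write $t_A,t_N$ for the function $t$ of the two matrices, and put
\[
g_t(z)=\sum_j\frac1{|\lambda_j-z|^2+t}.
\]

\emph{Step 1: eigenvalues with $t_A(z)\ge k$.} The matrix $(M_z+t)^{-1}$ differs from its analogue for $N$ by a matrix of bounded rank and norm at most $1/t$. The analogue for $N$ has constant diagonal. Let $H$ be the coordinate projection onto $J$ minus $|J|/n$. If $t_A(z)\ge k$, then
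\[
|\tr(\Sigma_zH)|\le C/k,\qquad \|H\|_{\Sigma_z}\le\|\Sigma_z\|_F\le k^{-1/2}.
\]
Theorem \ref{thm:main} and a union bound over $J$ give the claim for these eigenvalues. We must show that the expected number of other eigenvalues is $o(n)$.

\emph{Step 2: the circulant.} Since $p'\ne0$ on the circle, a disc of radius $r\ge1$ contains at most $Ckr$ of the $\lambda_j$. If $r\le k$ and the disc is centered at some $\lambda_j$, it contains at least $ckr$ of them.

By the upper bound, the terms of $g_t(z)$ with $|\lambda_j-z|>C_2k$ sum to at most $1/2$, for a large constant $C_2$. There are $O(k^2)$ other terms. So if $g_t(z)\ge1$, then $z$ lies within $C_2k$ of the spectrum of $N$, in a set of area $O(n)$. In that case the Cauchy--Schwarz inequality also gives
\begin{equation}\label{eq:slope}
-\partial_tg_t(z)\ge ck^{-2}.
\end{equation}
By the lower bound, there is $c_1>0$ such that $t_N(z)>(c_1k)^2$ whenever $z$ is within $c_1k$ of some $\lambda_j$.

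Put $V=C_3k^{5/3}$ with $C_3$ large, $\Omega=\{t_N>V\}$, and $\Psi_t(z)=\sum_j\log(|\lambda_j-z|^2+t)-t$. The function $t_N$ is smooth where it is positive. Hence the vector field
\[
(\nabla_z\Psi_t)\big|_{t=\max(t_N(z),V)}-\nabla_z\Psi_V
\]
is Lipschitz and vanishes outside the bounded set $\Omega$. On $\Omega$ it equals $\nabla(\Phi_N-\Psi_V)$, because $\partial_t\Psi_t=0$ at $t=t_N(z)$. Its divergence vanishes almost everywhere outside $\Omega$ and has integral zero. Therefore
\[
\nu_N(\Omega)=\sum_j\int_\Omega\frac{V\,d^2z}{\pi(|z-\lambda_j|^2+V)^2}
\ge\frac{n(c_1k)^2}{(c_1k)^2+V}\ge n-Cnk^{-1/3}.
\]

\emph{Step 3: counting.} Choose a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\phi=\chi\big(k^{1/3}(g_k-1)\big)$. By \eqref{eq:slope} and the convexity of $g_t$ in $t$, we have $\phi=1$ on $\Omega$. Where $\phi>0$, we have $\tr(M_z+k)^{-1}\ge g_k-C/k>1$, so $t_A>k$. Since $|\nabla g_k|\le g_k/\sqrt k$ and $|\Delta g_k|\le4g_k/k$,
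\[
\|\Delta\phi\|_{L^\infty}\le Ck^{-1/3},\qquad \|\Delta\phi\|_{L^1}\le Cnk^{-1/3}.
\]

Restricting the maximum that defines $\Phi$ to $t\ge1$ changes it by at most $1$. For $t\geq1$, eigenvalue interlacing shows that the log-determinants for $A$ and $N$ differ by $O(\log n)$. Thus $|\Phi_A-\Phi_N|\le C\log n$ on the support of $\phi$. Theorem \ref{thm:values} now yields
\[
\E\sum_j\phi(\tilde\lambda_j)\ge\nu_N(\Omega)-Cnk^{-1/3}\log n\ge n-Cnk^{-1/3}\log n .
\]
Markov's inequality completes the proof.
\end{proof}

\section{Proofs of the technical lemmas}\label{sec:lemmas}

Fix a state. For $t>0$, put $G=(M+t)^{-1}$. Let $\av{\cdot}$ denote the average over $t$ with respect to the probability density
\[
\mu(t)=e^{-t}\det(M+t)/Z(0).
\]
Since $\mu'/\mu=\tr G-1$, we have $\av{\tr G}=1-\mu(0)\le1$.

Put $\beta_i=G^{1/2}b_i$ and $p_i=1-\|\beta_i\|^2$. Then
\begin{equation}\label{eq:beta}
\sum_{i\in \mathcal I}\beta_i\beta_i^*=I-tG\preceq I,\qquad 0\le p_i\le1,\qquad
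\sum_{i\in \mathcal I}p_i=t\tr G-L .
\end{equation}
The Sherman--Morrison formula gives $\adj(M+t-b_ib_i^*)=\det(M+t)\,Q_i$, where
\[
Q_i=p_iG+Gb_ib_i^*G=G^{1/2}(p_i+\beta_i\beta_i^*)G^{1/2}.
\]
Thus $f_i(0)=(\av{Gb_i},\av{Q_i})$ and $0\preceq Q_i\preceq G$.

\subsection{Proof of Lemma \ref{lem:size}}
By \eqref{eq:beta} and $\|G\|\le1/t$,
\[
\sum_i\|Gb_i\|^2\le\tr G,\qquad
\sum_i\|Q_i\|\le\sum_i\Big(\frac{p_i}t+\|Gb_i\|^2\Big)\le2\tr G .
\]
Since $\tr\av{Q_i}\le1$, we have $\|\av{Q_i}\|_F^2\le\av{\|Q_i\|}$. Averaging the last display gives $\sum_i|f_i(0)|^2\le3$.

Both $\|Gb_i\|^2$ and $\|Q_i\|$ are at most $1/t$. If $L\ge1$, then $\tr G\ge L/t$, so $\av{1/t}\le1/L$. This proves the second claim.

Let $L=0$. By \eqref{eq:beta}, $p_i\ge t/(\|M\|+t)$, so $Q_i\succeq t/(\|M\|+t)^2$. Since $\mu(t+1)\ge e^{-1}\mu(t)$, the set $t\ge1$ has mass at least $1/e$. Integration by parts gives $\av t=1+\av{t\tr G}\le2n$, so the set $t>8n$ has mass at most $1/4$. Hence $\av{Q_i}\succeq c/(\|M\|+n)^2$, and Lemma \ref{lem:step} gives the third claim. \qed

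\subsection{Proof of Lemma \ref{lem:der}}
We use the one-dimensional Brascamp--Lieb inequality \cite[Theorem 4.1]{BL}. For a probability density $e^{-U}$ on an interval with $U''>0$, the variance of a square integrable $C^1$ function $g$ is at most the mean of $|g'|^2/U''$. In our case this reads
\begin{equation}\label{eq:BL}
\av{|g-\av g|^2}\le\av{|\partial_tg|^2/\|G\|_F^2}.
\end{equation}
It extends to vector-valued $g$ by summing over coordinates.

\emph{Step 1: concentration of $t$.} Note that $t_0\ge L$, and put $\rho=\max(t/t_0,t_0/t)$. Then $\rho^{-1}G_0\preceq G\preceq\rho G_0$. With $K=G^{1/2}HG^{1/2}$, it follows that
\begin{equation}\label{eq:rho}
\tr G\le\rho,\qquad 1/t\le\rho/L,\qquad \|K\|_F\le\rho\kappa .
\end{equation}
In the identity $\mu'/\mu=\tr G-\tr G_0$, every eigenvalue of $M$ contributes a term with the sign of $t_0-t$. At least $L$ eigenvalues vanish. Hence $\mu'/\mu\le-L/(2t_0)$ for $t\ge2t_0$, and $\mu'/\mu\ge L/(2t)$ for $t\le t_0/2$. Unimodality gives $\mu(2t_0)\le1/t_0$ and $\mu(t_0/2)\le2/t_0$. Integrating the two tails, with $L\ge8$, we find
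\begin{equation}\label{eq:rho4}
\av{\rho^4}\le C .
\end{equation}

\emph{Step 2: proof of \eqref{eq:hq}.} We have $h=\av{\tr GH}$. The resolvent identity gives
\[
|\tr(G-G_0)H|\le\kappa|t-t_0|\,\|G\|_F\le\kappa\big(\rho\,(t-t_0)^2\tr GG_0\big)^{1/2}.
\]
Moreover $(t-t_0)\tr GG_0=-\mu'/\mu$. Since $\mu(0)=0$, integration by parts yields $\av{(t-t_0)^2\tr GG_0}=1$. The first inequality in \eqref{eq:hq} follows from Cauchy--Schwarz and \eqref{eq:rho4}.

Put $\zeta=\tr GH-h$. Differentiating $\log Z$ twice gives
\[
q=\av{\|K\|_F^2}-\av{\zeta^2},
\]
so $q\le C\kappa^2$. Since $\partial_t\zeta=-\tr KG$, inequality \eqref{eq:BL} gives
\begin{align*}
q&\ge\Big\langle\|K\|_F^2-\frac{(\tr KG)^2}{\|G\|_F^2}\Big\rangle
=\big\langle\min_\tau\|H-\tau\|_G^2\big\rangle\\
&\ge\av{\rho^{-2}}\min_\tau\|H-\tau\|_{G_0}^2 .
\end{align*}
By \eqref{eq:rho4} and Jensen's inequality, $\av{\rho^{-2}}\ge c$. This proves \eqref{eq:hq}.

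We also need the fourth moment of $\zeta$, which is finite by \eqref{eq:rho} and \eqref{eq:rho4}. Applying \eqref{eq:BL} to $\zeta$ and to $\zeta^2$, we get
\[
\av{\zeta^4}\le4\av{\zeta^2\|K\|_F^2}+\av{\|K\|_F^2}^2
\le\tfrac12\av{\zeta^4}+9\av{\|K\|_F^4}.
\]
Hence
\begin{equation}\label{eq:zeta}
\av{\zeta^4}\le C\kappa^4 .
\end{equation}

\emph{Step 3: derivatives at fixed $t$.} Let $F=((Gb_i,Q_i))_{i\in \mathcal I}$, with squared norm $|F|^2=\sum_i|(Gb_i,Q_i)|^2$. We regard $F$ as a function of $s$ by replacing $M$ with $M+sH$. With $P=(I+sK)^{-1}$, its $i$th component is
\[
\Big(G^{1/2}P\beta_i,\ \ G^{1/2}\big[(1-\beta_i^*P\beta_i)P+P\beta_i\beta_i^*P\big]G^{1/2}\Big).
\]
For $j=1,2$, the $j$th derivative at $s=0$ is a combination, with bounded coefficients, of the terms
\begin{gather*}
G^{1/2}K^j\beta_i,\qquad p_iG^{1/2}K^jG^{1/2},\\
(\beta_i^*K^a\beta_i)\,G^{1/2}K^{j-a}G^{1/2},\qquad
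G^{1/2}K^a\beta_i\beta_i^*K^{j-a}G^{1/2}
\end{gather*}
with $1\le a\le j$, and of the adjoints of the terms of the last type. By \eqref{eq:beta},
\[
\sum_i\|K^a\beta_i\|^2\le\|K\|_F^{2a},\qquad \sum_ip_i^2\le t\tr G,\qquad \|\beta_i\|\le1 .
\]
We also have
\[
\|G^{1/2}K^{j-a}G^{1/2}\|_F\le\|K\|^{j-a}\|G\|_F,\qquad \|G\|^2\le\|G\|_F^2\le\frac{\tr G}t .
\]
Summed over $i$, the squared norms of the terms of the first type are therefore at most $\|K\|_F^{2j}/t$. For each other type, the sum is at most $\|K\|_F^{2j}(\tr G)/t$. By \eqref{eq:rho},
\begin{equation}\label{eq:Fs}
|\partial_s^jF|\le C\rho L^{-1/2}\|K\|_F^j\qquad(j=1,2).
\end{equation}

Differentiation in $t$ is the case $H=I$, in which $K=G$. So $|\partial_tF|\le C\rho L^{-1/2}\|G\|_F$. Write $f=(f_i)_{i\in \mathcal I}$, so that $f(0)=\av F$. Then \eqref{eq:BL} gives
\begin{equation}\label{eq:varF}
\av{|F-f(0)|^2}\le C/L .
\end{equation}

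\emph{Step 4: proof of \eqref{eq:der}.} The integrands that define $Z$ and $f$ are polynomials in $(s,t)$ multiplied by $e^{-t}$. We may therefore differentiate under the integral. At $s=0$, the density $e^{-t}\det(M+sH+t)/Z(s)$ has first derivative $\zeta\mu$ and second derivative $(\zeta^2-\|K\|_F^2+q)\mu$. Both have integral zero. Consequently,
\begin{align*}
f'(0)&=\av{\partial_sF}+\av{\zeta\,(F-f(0))},\\
f''(0)&=\av{\partial_s^2F}+2\av{\zeta\,\partial_sF}+\av{(\zeta^2-\|K\|_F^2)(F-f(0))}.
\end{align*}
The Cauchy--Schwarz inequality and \eqref{eq:rho}--\eqref{eq:varF} now give $|f'(0)|\le C\kappa/\sqrt L$ and $|f''(0)|\le C\kappa^2/\sqrt L$. This is \eqref{eq:der}. \qed

\end{document}
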